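# Uniform second-order estimates for Monge–Ampère equations with degenerating Kähler classes and oscillating densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the second-order estimate in the Calabi–Yau theorem is uniform over the whole Kähler cone of a complex torus. The Kähler metrics with a prescribed Ricci form are equivalent to the flat metrics in their classes with a single constant, even when the classes collapse at several rates or toward an irrational nef class. On an arbitrary compact Kähler manifold, we prove the corresponding estimate for volume forms that oscillate at finitely many unrelated scales with real-analytic phases. For the real equation, we obtain uniform interior Hessian bounds, and we show that optimal transport maps between Hölder densities on a torus are bi-Lipschitz uniformly in the flat metric. All three results follow from one local estimate, which needs no Diophantine condition and no separation of scales.

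**Keywords.** Monge–Ampère equation, Kähler cone, collapsing, homogenization, optimal transport

**MSC2020.** 32W20, 35J96, 35B27, 49Q22.

## 1. Introduction

### 1.1 Motivations

Let $(X,\omega)$ be a compact connected Kähler manifold of complex dimension $n$, and let $f>0$ be smooth. By Yau's theorem [Y], there is a unique Kähler form $\tilde\omega=\omega+i\partial\bar\partial\varphi$ with
$$\tilde\omega^n=cf\,\omega^n, \tag{1.1}$$
where the constant $c$ is fixed by the total volume. The central a priori bound in the proof is
$$C^{-1}\omega\le\tilde\omega\le C\omega. \tag{1.2}$$
Yau's constant involves $\Delta_\omega\log f$, so it is lost when $\omega$ collapses or when $f$ oscillates rapidly. We ask whether (1.2) itself survives these limits.

On a complex torus the two limits coincide. Every Kähler class contains exactly one flat form $\omega$. In linear coordinates that make $\omega$ Euclidean, a fixed function $F$ on the torus becomes $F(\lambda z)$ for an invertible real matrix $\lambda$, and (1.1) reads
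$$\det(u_{j\bar k})=cF(\lambda z).$$
Near the boundary of the Kähler cone, $\lambda$ carries several scales with no relation between them. If the kernel of the limit class is irrational, small divisors appear as well.

For degenerating classes, uniform $L^\infty$ bounds on $\varphi$ were obtained in [DP, EGZ]. Tosatti [To1] proved (1.2), away from the singular fibers, for Ricci-flat metrics collapsing at one rate along a holomorphic fibration. Higher-order estimates followed in [GTZ, HT]; see [To2] for a survey and for questions about more general degenerations. These arguments use the base and the fibers of the fibration, and an irrational class has neither. To our knowledge, a bound (1.2) valid on the whole Kähler cone was not known even for tori, except for constant $f$ or $n=1$, where it is trivial.

For oscillating data, uniform regularity of linear equations goes back to Avellaneda and Lin [AL]. Niu, Wang, Xu and Zhuge [NWXZ] recently proved uniform Lipschitz estimates for linear divergence-form equations with coefficients $A(\lambda x)$ and arbitrary $\lambda$. Periodic homogenization of the real Monge–Ampère equation was studied by Caffarelli and Li [CL], and convergence rates were obtained in [CGLWZ, JLTT]. Hu and Tu [HuT] treated the periodic complex equation. These works on Monge–Ampère equations concern a single small scale.

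### 1.2 Assumptions and main results

Write $\mathbb T^N=\mathbb R^N/\mathbb Z^N$. We consider functions $F$ on $\mathbb T^N$ satisfying
$$F\ge\Lambda^{-1},\qquad \|F\|_{C^s(\mathbb T^N)}\le\Lambda. \tag{1.3}$$
We take $s=2$ for complex equations and $s=\alpha\in(0,1)$ for real equations.

**Theorem 1.1 (Uniformity over the Kähler cone).** *Let $X=\mathbb C^n/\Gamma$ be a complex torus, identified with $\mathbb T^{2n}$ by a basis of $\Gamma$. Let $F\in C^\infty(\mathbb T^{2n})$ satisfy (1.3) with $s=2$. For every flat Kähler form $\omega$ on $X$, the solution of (1.1) with $f=F$ satisfies (1.2), and $C$ depends only on $n$ and $\Lambda$.*

The constant is thus independent of both the Kähler class and the complex structure. On a given torus, fixing $F$ amounts to fixing the Ricci form $-i\partial\bar\partial\log F$. If flat forms $\omega_i$ converge to a semipositive form $\omega_\infty$, then every weak limit of the metrics $\tilde\omega_i$ lies between $C^{-1}\omega_\infty$ and $C\omega_\infty$.

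**Theorem 1.2 (Oscillating volume forms).** *Let $(X,\omega)$ be a compact connected Kähler manifold. Let $V$ be a finite-dimensional space of real-valued real-analytic functions on $X$, and let $F\in C^\infty(X\times\mathbb T^N)$ be positive. There is a constant $C$ such that, for every $\Phi\in V^N$, the solution of (1.1) with $f(x)=F(x,\Phi(x))$ satisfies (1.2).*

This covers $f=F(x,\psi_1(x)/\varepsilon_1,\dots,\psi_N(x)/\varepsilon_N)$ with arbitrary $\varepsilon_j>0$. The analytic phases $\psi_j$ may have degenerate critical points.

**Theorem 1.3 (The real equation).** *Let $0<\alpha<1$.*

*(a) Let $\Omega\subset\mathbb R^n$ be convex with $B_1\subset\Omega\subset B_n$. Let $F$ satisfy (1.3) with $s=\alpha$, and let $\Phi:\mathbb R^n\to\mathbb R^N$ be a polynomial map of degree at most $D$. The convex solution of $\det D^2u=F(\Phi(x))$ in $\Omega$, $u=0$ on $\partial\Omega$, satisfies*
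$$C^{-1}I\le D^2u(x)\le CI\qquad\text{whenever }\operatorname{dist}(x,\partial\Omega)\ge t>0,$$
*where $C$ depends only on $n,N,D,\alpha,\Lambda,t$.*

*(b) Let $F,G$ be probability densities on $\mathbb T^n$ satisfying (1.3) with $s=\alpha$. Equip $\mathbb T^n$ with any flat metric. The optimal transport map from $F$ to $G$ for the squared distance is bi-Lipschitz in that metric, with a constant depending only on $n,\alpha,\Lambda$.*

Part (b) includes the anisotropic costs along which Brenier maps converge to the Knothe–Rosenblatt rearrangement [CGS, Bo]. The Hessians in these theorems have no uniform modulus of continuity, since their determinants oscillate. Some structure of the density is also necessary: for the real equation, a continuous positive density does not give a bounded Hessian [Wa].

We deduce all three theorems from a local estimate. Let $\mathbb K=\mathbb R$ or $\mathbb C$, and identify $\mathbb K^n$ with $\mathbb R^d$. Set
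$$Hu=\tfrac12D^2u\ \ (\mathbb K=\mathbb R),\qquad Hu=(u_{\bar jk})\ \ (\mathbb K=\mathbb C),\qquad \mathrm{MA}(u)=\det Hu.$$
Then $H|z|^2=I$. We use the following terms.

- A smooth function $u$ is *admissible* if $Hu>0$.
- A *null polynomial* is a real polynomial $p$ of degree at most two with $Hp=0$. The second-order Taylor polynomial of $u$ at $0$ is $\langle Hu(0)z,z\rangle$ plus a null polynomial.
- A function $u$ is *$\varepsilon$-flat* if $\big|u-|z|^2\big|\le\varepsilon$ on $B_3$.

Fix an integer $D\ge2$ and put $[h]=\sum_{1\le|\beta|\le D}|\partial^\beta h(0)|$. A real function $h\in C^\infty(\overline B_3)$ is *tame* if
$$\sup_{B_3}|\nabla^{D+1}h|\le\kappa_0[h],$$
where $\kappa_0=\kappa_0(d,D)>0$ is fixed in Lemma 2.1. A map $\Phi:\overline B_3\to\mathbb R^N$ is tame if $m\cdot\Phi$ is tame for every $m\in\mathbb Z^N$. Every polynomial map of degree at most $D$ is tame.

By a *solution* we mean an admissible $u\in C^\infty(\overline B_3)$ with
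$$\mathrm{MA}(u)=a\,\frac{F(\Phi(z))}{G(\Psi(\nabla u(z)))}. \tag{1.4}$$
Here $a>0$ is a constant, $F,G\in C^\infty(\mathbb T^N)$ satisfy (1.3), $\Phi$ is tame and $\Psi$ is affine. In the complex case we require $G\equiv1$. A constant is *universal* if it depends only on $n,N,D,s,\Lambda$.

**Theorem 1.4 (Local estimate).** *There are universal constants $\varepsilon_*>0$ and $C$ such that every $\varepsilon_*$-flat solution satisfies $C^{-1}I\le Hu(0)\le CI$.*

The proof uses compactness, so the constants are not explicit.

**Comparison with earlier work.** The small perturbation theorem of Cheng and Xu [CX] requires a density close to a constant. The recent interior estimates of Hu and Sheng [HS] depend on a Dini modulus of the density. Neither kind of hypothesis holds uniformly for (1.4). For the real equation with one period and a sufficiently regular homogenized solution, a Hessian bound can be extracted from the quadratic rate in [JLTT]. Theorem 1.3 allows several unseparated scales, irrational frequencies and nonlinear phases.

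Several techniques come from earlier work. The subset-sum count in Lemma 2.2, and its use to obtain summability over scales, are taken from [NWXZ], where older versions of the count are cited. We extend it to nonlinear phases and to a family of norms that changes with the scale. Iteration with changing linear normalizations is due to Caffarelli [C2] and was adapted to the complex equation in [CX]. Stability estimates in weak norms, related to our Lemma 3.1, appear in [CGLWZ, HuT]. Second differences are used to control entire solutions in [CL, HuT].

### 1.3 Proof outline

**Good scales.** We rescale a flat solution repeatedly, normalizing its approximate Hessian each time. Suppose the density at the $k$-th scale is within $\delta_k$ of a constant in a weak norm, with $\delta_k$ small. Then flatness improves up to an error $\delta_k^\theta$, where $\theta>0$ is small.

**Counting.** The normalizations depend on the solution. Nevertheless, $\sum_k\delta_k^\theta$ has a universal bound along every chain of rescalings. In particular, the number of bad scales is bounded.

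**Bad scales.** We cross each bad scale by compactness. The high frequencies of the density average out, and the limit equation has a regular density. In the real case, Caffarelli's theory shows that the limit is $C^2$. In the complex case we use flatness at the preceding scales. A local maximum principle for second differences gains a small factor at each of them, and this bounds the Laplacian of the limit.

**Organization of the paper.** Section 2 treats the densities, and Section 3 contains comparison estimates. Section 4 deals with good and bad scales. Theorem 1.4 is proved in Section 5, and Theorems 1.1–1.3 in Section 6.

## 2. Oscillating densities and a counting argument

This section does not involve the equation. For bounded $f$, define
$$\|f\|_{*,r}=\sup\Big\{\Big|\int f\zeta\Big|:\ \zeta\in C_c^1(B_r),\ |\nabla\zeta|\le1\Big\},\qquad \|f\|_*=\|f\|_{*,3}.$$
Fix $\zeta_0\in C_c^\infty(B_3)$ with $\zeta_0\ge0$ and $\int\zeta_0=1$. Set
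$$\bar f=\int f\zeta_0,\qquad \delta(f)=\|f-\bar f\|_*.$$
For every constant $c$ we have $|\bar f-c|\le C\|f-c\|_*$, and hence $\delta(f)\le C\|f-c\|_*$.

**Lemma 2.1.** *If $\kappa_0=\kappa_0(d,D)$ is small, every nonconstant tame function $h$ satisfies*
$$\|h-h(0)\|_{C^{D+1}(B_3)}\le C[h],\qquad \|e^{2\pi ih}\|_*\le C[h]^{-1/D}.$$

*Proof.* The first bound is Taylor's theorem. For the second, we may assume $[h]\ge1$.

A polynomial $q$ of degree at most $D$ with $[q]=1$ has a derivative of order between $1$ and $D$ that is a nonzero constant. By compactness, there is $c=c(d,D)>0$ such that every such $q$ satisfies $|\partial^\beta q|\ge2c$ on $B_3$ for some $1\le|\beta|\le D$. The function $h/[h]$ is within $C\kappa_0$ of its Taylor polynomial in $C^D(B_3)$. So for small $\kappa_0$ we have $|\partial^\beta h|\ge c[h]$ on $B_3$ for some such $\beta$.

The van der Corput lemma [St, Chapter VIII, Proposition 5] states that if $|\partial^\beta\phi|\ge1$ on the support of $\zeta$, then
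$$\Big|\int e^{it\phi}\zeta\Big|\le Ct^{-1/|\beta|}\big(\|\zeta\|_\infty+\|\nabla\zeta\|_{L^1}\big),$$
with $C$ controlled by the $C^{|\beta|+1}$ norm of $\phi$. Apply it to $\phi=(h-h(0))/(c[h])$. ∎

Let $T$ be an invertible linear map with $\|T\|\le1$. The chain rule gives
$$[h\circ T]\le C\|T\|[h],\qquad [h]\le C\|T^{-1}\|^D[h\circ T]. \tag{2.1}$$
We call $T$ a *contraction* if $\|T\|^{D+1}\|T^{-1}\|^D\le\tau$, which implies $\|T\|\le\tau$. By (2.1), we can fix $\tau=\tau(d,D)$ so that every contraction has the following properties:
$$T(B_3)\subset B_{1/2},\qquad [h\circ T]\le\tfrac12[h],\qquad h\text{ tame}\ \Rightarrow\ h\circ T\text{ tame}. \tag{2.2}$$

**Lemma 2.2 (Counting).** *Let $F$ satisfy (1.3). Let $\Phi_0,\Phi_1,\dots$ be a finite or infinite sequence of tame maps with $[m\cdot\Phi_{k+1}]\le\frac12[m\cdot\Phi_k]$ for all $m\in\mathbb Z^N$. For every $\theta>0$,*
$$\sum_k\delta(F\circ\Phi_k)^\theta\le C,$$
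*where $C$ depends only on $\theta$ and universal quantities.*

*Proof.* Take $\alpha=1/2$ if $s=2$. For an integer $K\ge2$, the Fejér mean $F_K$ has frequencies $|m|_\infty\le K$ and bounded coefficients, and $\|F-F_K\|_\infty\le CK^{-\alpha}$. Put $E=K^{D(N+1)}$. Call $k$ *resonant* if
$$E^{-1}\le[m\cdot\Phi_k]\le E\quad\text{for some }|m|_\infty\le K.$$
If $k$ is not resonant, Lemma 2.1 shows that each mode $e^{2\pi im\cdot\Phi_k}$ of $F_K\circ\Phi_k$ is within $CK^{-N-1}$ of a constant in $\|\cdot\|_*$. Therefore $\delta(F\circ\Phi_k)\le CK^{-\alpha}$.

We now count the resonant indices. Let $q=\lceil\log_2(4E^2)\rceil$. Let $k_1<\dots<k_\nu$ be resonant and congruent modulo $q$, with corresponding frequencies $m_1,\dots,m_\nu$. For $j<l$,
$$[m_j\cdot\Phi_{k_l}]\le2^{-q(l-j)}E\le4^{-(l-j)}E^{-1}.$$
Consequently
$$\sum_{j<l}[m_j\cdot\Phi_{k_l}]<E^{-1}\le[m_l\cdot\Phi_{k_l}].$$
Consider a nontrivial combination of the $m_j$ with coefficients in $\{-1,0,1\}$, and let $l$ be its last index with a nonzero coefficient. The last inequality shows that the combination has positive seminorm $[\,\cdot\,\Phi_{k_l}]$, so it is nonzero. The $2^\nu$ subset sums of the $m_j$ are therefore distinct. They lie in $[-\nu K,\nu K]^N$, so $2^\nu\le(2\nu K+1)^N$ and $\nu\le C\log K$.

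There are $q\le C\log K$ residue classes, so at most $C(\log K)^2$ indices are resonant. Taking $K=2^j$, we get
$$\#\{k:\delta(F\circ\Phi_k)>C2^{-\alpha j}\}\le Cj^2\qquad(j\ge1).$$
Since $\delta(F\circ\Phi_k)\le C$, summation over $j$ proves the lemma. ∎

Every sequence of tame maps $\Phi^i$ has a subsequence along which $[m\cdot\Phi^i]$ converges in $[0,\infty]$ for all $m$. There is then a subgroup $\Sigma\subset\mathbb Z^N$ such that
$$\sup_i[m\cdot\Phi^i]<\infty\ \ (m\in\Sigma),\qquad [m\cdot\Phi^i]\to\infty\ \ (m\notin\Sigma). \tag{2.3}$$
The quotient $\mathbb Z^N/\Sigma$ is torsion free, so a basis $m_1,\dots,m_r$ of $\Sigma$ extends to a basis of $\mathbb Z^N$. In the corresponding coordinates on $\mathbb T^N$, let $\Pi F$ be the average of $F$ over the last $N-r$ variables. Its Fourier series is the part of the series of $F$ supported in $\Sigma$.

**Lemma 2.3 (Weak limits).** *Suppose that the $F^i$ satisfy (1.3) and the tame maps $\Phi^i$ satisfy (2.3). Then $g^i=(\Pi F^i)\circ\Phi^i$ satisfies*
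$$\Lambda^{-1}\le g^i\le\Lambda,\qquad \|g^i\|_{C^s(B_3)}\le C_\Sigma\Big(1+\max_{j\le r}[m_j\cdot\Phi^i]\Big)^2,\qquad \|F^i\circ\Phi^i-g^i\|_*\to0.$$

*Proof.* The function $g^i$ has the form $\tilde F^i(m_1\cdot\Phi^i,\dots,m_r\cdot\Phi^i)$, where $\tilde F^i$ is bounded in $C^s(\mathbb T^r)$. The first two claims follow from this and Lemma 2.1.

The Fejér means of $F^i-\Pi F^i$ converge uniformly, at a rate independent of $i$, and contain only frequencies $m\notin\Sigma$. For each such $m$, Lemma 2.1 gives $\|e^{2\pi im\cdot\Phi^i}\|_*\to0$. ∎

## 3. Comparison estimates

In this section, constants depend only on $n$ and a number $\Lambda_1\ge1$.

For a smooth field $A$ of positive Hermitian or symmetric matrices, put $L_Aw=\operatorname{tr}(A\,Hw)$. In real coordinates $L_A=\tilde A^{pq}\partial_{pq}$, where $\tilde A$ is symmetric and positive, and $\det\tilde A=c_n(\det A)^{d/n}$. The Alexandrov–Bakelman–Pucci estimate [GT, Theorem 9.1] therefore has the following consequence. Suppose that $\Omega\subset B_3$, $\det A\ge c_0>0$, $L_Aw\ge-b$ in $\Omega$ for a constant $b\ge0$, and $w\le0$ on $\partial\Omega$. Then
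$$\sup_\Omega w\le C(n,c_0)\,b\,|\{w>0\}|^{1/d}. \tag{3.1}$$

We will also use that $\det^{1/n}$ is concave on positive matrices, and that $\operatorname{tr}(AB)\ge n(\det A\det B)^{1/n}$. Finally, the Dirichlet problem for $\mathrm{MA}$ in a ball, with smooth boundary data and a smooth positive density, has an admissible solution that is smooth up to the boundary [CNS, CKNS].

**Lemma 3.1 (Weak stability).** *Let $u,v\in C^\infty(\overline B_1)$ be admissible, with $u=v$ on $\partial B_1$ and $|u|\le\Lambda_1$. Assume that $\mathrm{MA}(u)$ and $\mathrm{MA}(v)$ take values in $[\Lambda_1^{-1},\Lambda_1]$. Then*
$$\|u-v\|_{L^\infty(B_1)}\le C\|\mathrm{MA}(u)-\mathrm{MA}(v)\|_{*,1}^{1/(3d+6)}.$$

*Proof.* Let $w=u-v$ and $f=\mathrm{MA}(u)-\mathrm{MA}(v)$. Then $L_Aw=f$, where
$$A=\int_0^1\operatorname{cof}H(v+tw)\,dt,\qquad \operatorname{cof}P=(\det P)P^{-1}.$$
Concavity gives $\det A\ge c$, so $|w|\le C$ by (3.1). Cofactor matrices of Hessians are divergence free, so $L_A=\operatorname{div}(\tilde A\nabla\,\cdot\,)$.

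The function $\phi=\Lambda_1+1-u$ satisfies $1\le\phi\le C$ and $-L_A\phi\ge c$. Integrating the pointwise inequality $\tilde A\nabla\phi\cdot\nabla(w^2/\phi)\le\tilde A\nabla w\cdot\nabla w$, we obtain
$$\int w^2\le C\int\tilde A\nabla w\cdot\nabla w=-C\int wf.$$

Let $0<\sigma<1/4$. Since $u$ and $v$ are bounded and subharmonic, Caccioppoli's inequality gives $\|\nabla w\|_{L^2(B_{1-\sigma})}\le C/\sigma$. Multiply $w$ by a standard cutoff that equals $1$ on $B_{1-2\sigma}$ and is supported in $B_{1-\sigma}$, and mollify at scale $\sigma^2$. The result $\zeta\in C_c^1(B_1)$ satisfies $\|w-\zeta\|_{L^1}\le C\sigma$ and $|\nabla\zeta|\le C\sigma^{-2}$. Hence
$$\Big|\int wf\Big|\le C\sigma+C\sigma^{-2}\|f\|_{*,1}.$$
Optimizing in $\sigma$ gives $\int w^2\le C\|f\|_{*,1}^{1/3}$.

Finally, apply (3.1) to $\pm w-t$. Together with Chebyshev's inequality, this gives
$$\|w\|_\infty\le t+C\Big(t^{-2}\int w^2\Big)^{1/d}\qquad(t>0).$$
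Choose $t=(\int w^2)^{1/(d+2)}$. ∎

**Lemma 3.2 (Constant density).** *There is $\eta_0=\eta_0(n)>0$ with the following property. If $v$ is admissible on $\overline B_1$, $\mathrm{MA}(v)$ is constant, and $\big|v-|z|^2\big|\le\eta\le\eta_0$, then $\big\|v-|z|^2\big\|_{C^3(B_{1/2})}\le C\eta$.*

*Proof.* We may assume $\eta>0$. The function $v-(1+3\eta)|z|^2$ has an interior maximum, and $v-(1-3\eta)|z|^2$ has an interior minimum. Hence $|\mathrm{MA}(v)-1|\le C\eta$. After multiplying $v$ by a constant, we may assume $\mathrm{MA}(v)=1$.

Savin's theorem [Sa] states that a solution of this equation sufficiently close to $|z|^2$ in $L^\infty(B_1)$ has a dimensional $C^4(B_{3/4})$ bound. For the complex case see [W2] and [CX, Lemma 2.1]. Thus $v-|z|^2$ solves a homogeneous linear uniformly elliptic equation with coefficients bounded in $C^2(B_{3/4})$. The Schauder estimates finish the proof. ∎

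**Lemma 3.3 (Local maximum principle).** *Let $v$ be admissible and $\varepsilon$-flat, with $0<\varepsilon\le1$ and $\mathrm{MA}(v)\le\Lambda_1$. Set $A=(Hv)^{-1}$. If $W$ is smooth, $0\le W\le M$ and $L_AW\ge-b$ on $\overline B_1$, with $b\ge0$, then*
$$\sup_{B_{1/2}}W\le C\Big(\varepsilon M+b+\varepsilon^{-d}\int_{B_1}W\Big).$$

*Proof.* Fix $z_0\in B_{1/2}$ and put $\psi=v-\big(|z|^2-|z-z_0|^2\big)+\varepsilon$. The term in parentheses is affine, so $L_A\psi=n$. Also $\psi\ge|z-z_0|^2$ and $\psi(z_0)\le2\varepsilon$.

Let $t=\varepsilon^{-d}\int_{B_1}W$, which we may assume positive. The function $W-t-4M\psi$ is nonpositive on $\partial B_{1/2}(z_0)$. Its positivity set lies in $\{W>t\}$, which has measure at most $\varepsilon^d$. By (3.1),
$$W(z_0)\le t+8\varepsilon M+C(b+4nM)\varepsilon.\qquad∎$$

In the real case we use two facts from Caffarelli's theory [C1, C2, C3]; see also [Fi, Chapter 4].

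**(R1)** Let $\Omega$ be convex with $B_{1/2}\subset\Omega\subset B_{2n}$. Let $u$ be convex, with $u=0$ on $\partial\Omega$ and $\Lambda_1^{-1}\le\mathrm{MA}(u)\le\Lambda_1$. There is $\beta=\beta(n,\Lambda_1)\in(0,1)$ such that, on compact subsets,
$$c|x-y|^{1/\beta}\le|\nabla u(x)-\nabla u(y)|\le C|x-y|^\beta.$$
Here $c$ and $C$ also depend on the distance to $\partial\Omega$.

**(R2)** A strictly convex Alexandrov solution with a positive Hölder continuous density is $C^2$. It is smooth if the density is smooth.

## 4. Improvement of flatness and compactness

We first describe the rescalings. A *step* consists of a number $r>0$, a positive matrix $P$ and a null polynomial $p$, such that both $rP^{-1/2}$ and $rP^{1/2}$ are contractions. For fixed $P$, this condition holds for all small $r$. The step transforms $u$ into
$$u'(z)=r^{-2}(u-p)(Tz),\qquad T=rP^{-1/2}. \tag{4.1}$$
We have $Hu'=P^{-1/2}(Hu\circ T)P^{-1/2}$.

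If $u$ is a solution, then $u'$ is a solution with the same $F,G$ and with $a'=a/\det P$. Its phases are
$$\Phi'=\Phi\circ T,\qquad \Psi'(y)=\Psi(\nabla p+rP^{1/2}y),$$
where the second formula is needed only in the real case. By (2.2), a step at least halves each of the seminorms $[m\cdot\Phi]$ and $[m\cdot\Psi]$.

A *chain* is a sequence of solutions in which each is obtained from the preceding one by a step. Put
$$\delta_u=\delta(F\circ\Phi)+\delta(G\circ\Psi).$$
By Lemma 2.2, every chain satisfies
$$\sum_k\delta_{u_k}^\theta\le C_\theta\qquad(\theta>0). \tag{4.2}$$

If a solution $u$ is $\frac12$-flat, then $u-2|z|^2$ has an interior maximum and $u-\frac12|z|^2$ has an interior minimum. Evaluating (1.4) at these points gives
$$\Lambda_1^{-1}\le a\le\Lambda_1,\qquad \Lambda_1^{-1}\le\mathrm{MA}(u)\le\Lambda_1, \tag{4.3}$$
with $\Lambda_1$ universal.

### 4.1 Good scales

The first lemma handles the dependence of (1.4) on $\nabla u$.

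**Lemma 4.1.** *There are universal $\varepsilon_1,\gamma>0$ with the following property. Let $u$ be an $\varepsilon_1$-flat solution. Let $g_1,g_2:B_3\to[\Lambda^{-1},\Lambda]$ have $C^s$ norms at most $K$, with $g_2\equiv1$ in the complex case. Then*
$$\Big\|\mathrm{MA}(u)-\frac{ag_1}{g_2(\nabla u)}\Big\|_{*,1}\le C_K\big(\|F\circ\Phi-g_1\|_*+\|G\circ\Psi-g_2\|_*\big)^\gamma.$$
*In the real case, $\nabla u$ and its inverse also satisfy universal Hölder bounds on $B_1$ and $\nabla u(B_1)$, respectively.*

*Proof.* The complex case follows from (4.3). In the real case, convexity and flatness give $|\nabla u(x)-2x|\le3\sqrt{\varepsilon_1}$ on $\overline B_1$. For small $\varepsilon_1$, it follows that $\nabla u(B_1)\subset B_{5/2}$. It also follows that the section
$$\{y:u(y)<u(x)+\nabla u(x)\cdot(y-x)+1\}$$
lies between $B_{1/2}(x)$ and $B_{3/2}(x)$ for each $x\in\overline B_1$. Now (R1) gives the Hölder bounds for nearby points. For points far apart they follow from the bound on $\nabla u-2x$.

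Let $\zeta\in C_c^1(B_1)$ with $|\nabla\zeta|\le1$. Define $\zeta_1=\zeta/g_2(\nabla u)$ and $\zeta_2=\zeta_1\circ(\nabla u)^{-1}$, both extended by zero. They are supported in $B_{5/2}$ and bounded by $C_K$ in $C^{\gamma_0}$, where $\gamma_0=\alpha\beta^2$. The substitution $y=\nabla u(x)$ and equation (1.4) give
$$\int\zeta\Big(\mathrm{MA}(u)-\frac{ag_1}{g_2(\nabla u)}\Big)dx=2^{-n}\int\zeta_2\,(g_2-G\circ\Psi)\,dy+a\int\zeta_1\,(F\circ\Phi-g_1)\,dx.$$
For bounded $f$, mollifying $\zeta_j$ at scale $\sigma<1/4$ gives $|\int\zeta_jf|\le C_K(\sigma^{\gamma_0}+\sigma^{-1}\|f\|_*)$. The lemma follows with $\gamma=\gamma_0/2$. ∎

**Proposition 4.2 (Improvement of flatness).** *There are universal $\rho,\theta,\bar\varepsilon\in(0,1)$ and $C_1\ge1$ with the following property. If $u$ is an $\varepsilon$-flat solution and $\varepsilon+\delta_u^\theta\le\bar\varepsilon$, then there is a step with $r=\rho$ such that*
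$$\|P-I\|\le C_1(\varepsilon+\delta_u^\theta)\le\tfrac12,\qquad u'\text{ is }\big(\tfrac12\varepsilon+C_1\delta_u^\theta\big)\text{-flat}.$$

*Proof.* Let $c=a\,\overline{F\circ\Phi}\big/\overline{G\circ\Psi}$. Solve $\mathrm{MA}(v)=c$ in $B_1$ with $v=u$ on $\partial B_1$. Lemma 4.1 with constant $g_1,g_2$, followed by Lemma 3.1, gives
$$\|u-v\|_{L^\infty(B_1)}\le C\delta_u^\theta,\qquad\theta=\gamma/(3d+6).$$
Thus $v$ is within $\eta=\varepsilon+C\delta_u^\theta$ of $|z|^2$. By Lemma 3.2, the matrix $P=Hv(0)$ satisfies $\|P-I\|\le C\eta$, and
$$|v(z)-p(z)-\langle Pz,z\rangle|\le C\eta|z|^3\quad\text{in }B_{1/2}$$
for a null polynomial $p$. The rescaling (4.1) with $r=\rho$ then satisfies
$$\big|u'-|z|^2\big|\le C\rho\eta+C\rho^{-2}\delta_u^\theta\quad\text{in }B_3.$$
Choose $\rho$ so that $C\rho\le1/2$ and so that $\rho P^{\pm1/2}$ are contractions whenever $\|P-I\|\le1/2$. Then choose $C_1$, and finally $\bar\varepsilon$. ∎

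### 4.2 Bad scales

Put $R=2/\rho$. We fix a universal $\varepsilon_0\le\min\{\bar\varepsilon/2,\varepsilon_1,1/8\}$ such that
$$C_2\,\varepsilon_0R^{2D+2}\le\tfrac12. \tag{4.4}$$
Here $C_2$ is twice the constant of Lemma 3.3, with $\Lambda_1$ as in (4.3). We take $\Lambda_1$ large enough that it also bounds $a\,\Pi F$ and its reciprocal.

**Proposition 4.3 (Compactness).** *For each $i$, let $u^i_0,\dots,u^i_{k_i}$ be a chain of $\varepsilon_0$-flat solutions, where $k_i\to\infty$ and $F,G$ may depend on $i$. Suppose that there is $B$, independent of $i$, such that any $l$ consecutive steps satisfy*
$$\prod\|T_k^{-1}\|\le BR^l,\qquad\prod r_k^{-1}\le BR^l. \tag{4.5}$$
*Then a subsequence of $u^i_{k_i}$ converges uniformly on $B_1$ to a function $U$ that is $C^2$ near $0$ and has $HU(0)>0$.*

*Proof.* Pass to a subsequence along which the phases of the last solutions $u^i_{k_i}$ satisfy (2.3).

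**The real case.** By Lemma 4.1, a subsequence converges in $C^1(\overline B_1)$ to a strictly convex $U$ whose gradient is Hölder continuous. Apply Lemma 2.3 to both $F\circ\Phi$ and $G\circ\Psi$. Along a further subsequence, the resulting functions converge uniformly to positive Hölder functions $g_1,g_2$, and the constants $a$ converge. Lemma 4.1 and the weak continuity of Monge–Ampère measures give
$$\mathrm{MA}(U)=ag_1/g_2(\nabla U)\quad\text{in }B_1.$$
The conclusion follows from (R2).

**The complex case.** We drop the index $i$ and write $k=k_i$. The letter $C_0$ denotes constants that may depend on the sequence and on $\varepsilon_0$, but not on $i,l,L,\sigma$.

*Step 1. The preceding scales.* Composing the last $l$ steps gives
$$u_k(z)=s_l\,(u_{k-l}-p_l)(S_l^{-1}z), \tag{4.6}$$
where $p_l$ is a null polynomial and $S_l^{-1}=T_{k-l}\cdots T_{k-1}$. By (2.2) and (4.5),
$$\|S_l^{-1}\|\le1,\qquad\|S_l\|\le BR^l,\qquad1\le s_l\le B^2R^{2l},\qquad S_{l-1}(B_3)\subset S_l(B_{1/2}).$$
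By (2.1) and (2.2),
$$[m\cdot\Phi_k]\le[m\cdot\Phi_{k-l}]\le C_0R^{Dl}[m\cdot\Phi_k].$$
So for each fixed $l$, the phases $\Phi_{k-l}$ satisfy (2.3) with the same subgroup $\Sigma$. Set $g_l=a_{k-l}(\Pi F)\circ\Phi_{k-l}$. Lemma 2.3 gives
$$\|g_l^{1/n}\|_{C^2(B_3)}\le C_0R^{2Dl},\qquad\|\mathrm{MA}(u_{k-l})-g_l\|_*\to0\quad(i\to\infty). \tag{4.7}$$

Fix $L$, and let $v_{k-L-1}$ solve $\mathrm{MA}(v_{k-L-1})=g_{L+1}$ in $B_1$ with the boundary values of $u_{k-L-1}$. Apply the last $L+1$ steps of the chain to this function. We obtain functions $v_{k-l}$ on $\overline B_3$, for $0\le l\le L$, with $\mathrm{MA}(v_{k-l})=g_l$. By Lemma 3.1 and (4.7),
$$\max_{0\le l\le L}\|v_{k-l}-u_{k-l}\|_{L^\infty(B_3)}\to0\quad(i\to\infty). \tag{4.8}$$
In particular, they are all $2\varepsilon_0$-flat for large $i$. The analogue of (4.6) extends $v_k$ to $S_L(B_3)$.

*Step 2. Second differences.* Let $\chi\ge0$ be a smooth radial mollifier supported in $B_1$, and let $0<\sigma<1$. Set
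$$W=v_k*\chi_\sigma-v_k\quad\text{on }S_L(B_2),\qquad M_l=\sup_{S_l(B_1)}W.$$
Since $v_k$ is subharmonic, $W\ge0$.

Fix $1\le l\le L$ and write $v=v_{k-l}$. Pluriharmonic functions have the mean value property, so the null polynomial in (4.6) does not contribute to $W$. Therefore
$$W\circ S_l=s_l(\hat v-v)\quad\text{on }B_2,\qquad \hat v(z):=\int v(z-\sigma S_l^{-1}y)\,\chi(y)\,dy.$$
In particular $M_L\le C_0R^{2L}$.

Let $A=(Hv)^{-1}$. By concavity, the evenness of $\chi$, and (4.7),
$$L_A\hat v\ge n\Big(\frac{\mathrm{MA}(\hat v)}{g_l}\Big)^{1/n}\ge n\,\frac{\widehat{g_l^{1/n}}}{g_l^{1/n}}\ge n-C_0\sigma^2R^{2Dl}.$$
Since $L_Av=n$, we conclude that
$$L_A(W\circ S_l)\ge-C_0\sigma^2R^{(2D+2)l}.$$

Next take a fixed $\xi\in C_c^\infty(B_2)$ with $\xi\ge0$ and $\xi=1$ on $B_1$. Evenness gives $|\hat\xi-\xi|\le C\sigma^2$. Hence
$$\int_{B_1}W\circ S_l\le s_l\int\xi(\hat v-v)=s_l\int v(\hat\xi-\xi)\le C_0\sigma^2R^{2l}.$$

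Apply Lemma 3.3 with $\varepsilon=2\varepsilon_0$. Since $S_{l-1}(B_1)\subset S_l(B_{1/2})$, we obtain
$$M_{l-1}\le C_2\varepsilon_0M_l+C_0\sigma^2R^{(2D+2)l}\qquad(1\le l\le L).$$
Iterating this inequality and using (4.4) gives
$$M_0\le C_0\sigma^2+C_02^{-L}.$$

*Step 3. The limit.* By (4.8) we may replace $v_k$ by $u_k$ in the last bound, at the cost of an error that tends to zero as $i\to\infty$. We then let $L\to\infty$ and obtain
$$\limsup_{i\to\infty}\ \sup_{B_1}\,(u_k*\chi_\sigma-u_k)\le C_0\sigma^2\qquad(0<\sigma<1).$$
We also have $u_k\le u_k*\chi_\sigma$. For fixed $\sigma$, the functions $u_k*\chi_\sigma$ are bounded and equicontinuous. A subsequence of $u_k$ therefore converges uniformly on $B_1$ to a continuous plurisubharmonic function $U$, with
$$0\le U*\chi_\sigma-U\le C_0\sigma^2\quad\text{in }B_{1-\sigma}.$$
Dividing by $\sigma^2$ and letting $\sigma\to0$ shows that $\Delta U\in L^\infty(B_1)$.

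By (4.7), we may assume that $g_0$ converges uniformly to a positive $g\in C^{1,1}$. The Monge–Ampère operator is continuous under uniform convergence [BT], so $\mathrm{MA}(U)=g$ in the Bedford–Taylor sense. A continuous plurisubharmonic solution with bounded Laplacian and positive Hölder density is $C^2$; see [W1] and [LLZ]. Finally, $\det HU(0)=g(0)>0$, so $HU(0)>0$. ∎

## 5. Uniform Hessian estimates

We now combine the two propositions with the counting bound (4.2).

*Proof of Theorem 1.4.* Suppose that the theorem fails. Then there are $\epsilon_i$-flat solutions $u^i$, with the same $n,N,D,s,\Lambda$, such that $\epsilon_i\to0$ and
$$\|Hu^i(0)\|+\|(Hu^i(0))^{-1}\|\to\infty. \tag{5.1}$$

*Step 1. Construction of the chains.* Start from $u^i_0=u^i$. Apply the step $(r,P,p)=(\rho,I,0)$ a total of $k_i^0$ times, where $k_i^0\to\infty$ is chosen so that $\rho^{-2k_i^0}\epsilon_i\le\varepsilon_0$. All the resulting solutions are $\varepsilon_0$-flat.

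Call an index $k\ge k_i^0$ *good* if $C_1\delta_{u^i_k}^\theta\le\varepsilon_0/2$, and *bad* otherwise. At a good index we use Proposition 4.2, which again produces an $\varepsilon_0$-flat solution. By (4.2), no chain contains more than $J$ bad indices, where $J$ is universal.

We cross the bad indices by induction. Suppose that, along a subsequence, the first $j\ge0$ bad indices have been crossed by $j$ *exceptional steps*. We assume that these steps do not depend on $i$ and that they produce $\varepsilon_0$-flat solutions. Continue each chain through good indices for as long as possible.

Suppose that another bad index $k_i$ is reached for infinitely many $i$. The nonexceptional steps have $r^{-1}\le R$ and $\|T^{-1}\|\le R$, so (4.5) holds with $B$ independent of $i$. Also $k_i\ge k_i^0\to\infty$. By Proposition 4.3, a subsequence of $u^i_{k_i}$ converges uniformly on $B_1$ to some $U$ that is $C^2$ near $0$.

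Write the Taylor polynomial of $U$ at $0$ as $p(z)+\langle Pz,z\rangle$, with $p$ null and $P>0$. For sufficiently small $r$, the triple $(r,P,p)$ is a step, and it transforms $U$ into an $\varepsilon_0/2$-flat function. For large $i$, the same step transforms $u^i_{k_i}$ into an $\varepsilon_0$-flat solution. We take it as the next exceptional step.

This can happen at most $J$ times. Along a subsequence, we therefore obtain infinite chains of $\varepsilon_0$-flat solutions with $j\le J$ exceptional steps, all independent of $i$.

*Step 2. The normalizations stay bounded.* Let $e_k=\big\|u^i_k-|z|^2\big\|_{L^\infty(B_3)}$ and $\delta_k=\delta_{u^i_k}$. At good indices,
$$e_{k+1}\le\tfrac12e_k+C_1\delta_k^\theta,\qquad\|P_k-I\|\le C_1(e_k+\delta_k^\theta).$$
At $k=k_i^0$, and after each exceptional step, we have $e_k\le\varepsilon_0$. Summing and using (4.2), we find
$$\sum_{k\ge k_i^0}e_k\le2(J+1)\varepsilon_0+2C_1C_\theta,\qquad\sum_{k\text{ good}}\|P_k-I\|\le C.$$
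The initial steps have $P_k=I$, and the exceptional steps are fixed. Hence the products
$$Q_k=P_0^{-1/2}\cdots P_{k-1}^{-1/2}$$
and their inverses are bounded independently of $k$ and $i$.

*Step 3. Conclusion.* Fix $i$ and let $t_k=r_0\cdots r_{k-1}$, which tends to zero. Up to a null polynomial, $u^i_k(z)$ equals $t_k^{-2}u^i(t_kQ_kz)$. In particular,
$$Hu^i_k(0)=Q_k^*\,Hu^i(0)\,Q_k.$$
Since $u^i$ is smooth, $u^i_k$ equals $\langle Hu^i_k(0)z,z\rangle$ plus a null polynomial, up to an error that tends to zero uniformly on $B_3$ as $k\to\infty$.

Let $\mathbf e$ be a unit vector. Average $u^i_k$ over $\{t\mathbf e:t\in\mathbb K,\ |t|=1\}$ and subtract its value at $0$. This removes the null polynomial, and flatness gives
$$|\langle Hu^i_k(0)\mathbf e,\mathbf e\rangle-1|\le2\varepsilon_0+o(1).$$
So $\frac12I\le Hu_k^i(0)\le2I$ for large $k$. By Step 2, $Hu^i(0)$ and its inverse are bounded independently of $i$. This contradicts (5.1). ∎

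## 6. Global estimates

To apply Theorem 1.4, it remains to find one scale at which the solution is flat.

### 6.1 Complex tori

*Proof of Theorem 1.1.* Choose complex linear coordinates with $\omega=i\partial\bar\partial|z|^2$. The identification $X\cong\mathbb T^{2n}$ is induced by a real linear map $\lambda$. The lifted potential $\varphi$ is periodic, hence bounded. For $z_0\in\mathbb C^n$ and large $t$, the function
$$u(z)=|z|^2+t^{-2}\varphi(z_0+tz)$$
is therefore $\varepsilon_*$-flat. It satisfies $\mathrm{MA}(u)=cF(\lambda z_0+t\lambda z)$, and this phase is affine, hence tame. Theorem 1.4, with $N=2n$ and $D=2$, bounds $Hu(0)=I+H\varphi(z_0)$ from above and below. This is (1.2) at $z_0$. ∎

### 6.2 Compact Kähler manifolds

*Proof of Theorem 1.2.* We may assume that $V$ contains the constants. Suppose that (1.2) fails with constant $i$ for a phase $\Phi^i\in V^N$ at a point $x_i$. We may assume $x_i\to x_\infty$.

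*Step 1. Analytic phases are tame at small scales.* Take a holomorphic coordinate ball centered at any point of $X$. Let $V'$ be the span of $V$ and the real coordinate functions. By analyticity and finite dimension, there is $D\ge2$ such that
$$\sum_{1\le|\beta|\le D}|\partial^\beta h(x)|$$
is a norm on $V'/\mathbb R$ when $x=0$. By continuity, these norms are uniformly equivalent for $x$ near $0$, and they dominate $\sup|\nabla^{D+1}h|$ near $0$. Fix an invertible matrix $Q$. By (2.1), for all sufficiently small $r$, every function
$$z\mapsto h(x+rQz),\qquad h\in V',\ x\text{ near }0, \tag{6.1}$$
is tame.

*Step 2. Convergence of the potentials.* Pass to a subsequence so that $m\cdot\Phi^i$ is bounded in $V/\mathbb R$ for $m$ in a subgroup $\Sigma$, and tends to infinity in $V/\mathbb R$ for $m\notin\Sigma$. Since $X$ is connected, restriction of $V$ to a coordinate ball is injective. Step 1 and Lemma 2.1 thus show that $e^{2\pi im\cdot\Phi^i}$ tends weakly to zero on $X$ for $m\notin\Sigma$.

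For $m$ in a basis of $\Sigma$, we may assume that $m\cdot\Phi^i$ converges in $V$ after subtracting integers. Approximate $F$ by its Fejér means in the periodic variables, as in Lemma 2.3. It follows that $F(x,\Phi^i(x))$ converges weakly to a smooth positive function $f_\infty$.

Normalize the potentials by $\sup\varphi_i=0$. Their densities are uniformly bounded, so they are bounded in a Hölder space by Kołodziej's theorem [K]. Every uniform limit is a continuous $\omega$-plurisubharmonic solution of (1.1) with $f=f_\infty$ [BT]. Such solutions are unique up to a constant [Bl]. Hence $\varphi_i$ converges uniformly to the smooth solution $\varphi_\infty$ given by Yau's theorem.

*Step 3. Flatness.* Use coordinates centered at $x_\infty$, and let $\phi$ be a local potential of $\omega$. Choose a smooth positive function $\tilde F$ on $\mathbb T^{2n+N}$ that agrees with $F(x,Y)\det H\phi(x)$ for $x$ near $0$. This function and the integer $D$ from Step 1 determine $\varepsilon_*$.

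Write the Taylor polynomial of $\phi+\varphi_\infty$ at $0$ as $p(z)+\langle Pz,z\rangle$, and set
$$u^i(z)=r^{-2}\big[(\phi+\varphi_i)(x_i+rP^{-1/2}z)-p(rP^{-1/2}z)\big].$$
Choose $r$ small, and then $i$ large. Then $u^i$ is $\varepsilon_*$-flat. It solves (1.4) with the function $\tilde F$ and the phase $(x,\Phi^i(x))$ evaluated at $x=x_i+rP^{-1/2}z$. This phase is tame by (6.1). Theorem 1.4 gives (1.2) at $x_i$ with a constant independent of $i$, a contradiction. ∎

### 6.3 The real equation and optimal transport

*Proof of Theorem 1.3.* (a) Mollify $F$ and use the stability of Alexandrov solutions. Two-sided Hessian bounds pass to uniform limits, so we may assume that $F$ is smooth. Then $u$ is smooth in $\Omega$ by (R1) and (R2).

Suppose that the estimate fails along a sequence of solutions $u^i$ and points $x_i$. Put $U^i(z)=u^i(x_i+tz/4)$. By the Alexandrov maximum principle and (R1), a subsequence converges uniformly on $B_3$ to a strictly convex function $U$. Polynomial phases remain tame under all affine changes of variables. So Lemma 2.3 shows, along a further subsequence, that $\mathrm{MA}(U)$ has a positive Hölder density.

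By (R2), $U$ is $C^2$ and $HU(0)>0$. A single step therefore makes $U$ $\varepsilon_*/2$-flat, and it makes $U^i$ $\varepsilon_*$-flat for large $i$. Theorem 1.4 bounds $D^2u^i(x_i)$ from above and below independently of $i$, a contradiction.

(b) By mollification and the stability of optimal maps, we may assume that $F$ and $G$ are smooth. Choose linear coordinates in which the metric is Euclidean. Up to a common constant factor, the densities become $F(\lambda x)$ and $G(\lambda y)$ for an invertible matrix $\lambda$.

By Cordero-Erausquin's theorem [CE], whose proof applies to any lattice, the optimal map is $x+\nabla\varphi(x)$. Here $\varphi$ is smooth and periodic, $I+D^2\varphi>0$, and
$$\det(I+D^2\varphi)=\frac{F(\lambda x)}{G(\lambda(x+\nabla\varphi))}.$$
Fix $x_0$. For large $t$, the function $u(z)=|z|^2+2t^{-2}\varphi(x_0+tz)$ is $\varepsilon_*$-flat. It solves (1.4) with $a=1$ and
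$$\Phi(z)=\lambda(x_0+tz),\qquad\Psi(y)=\lambda\big(x_0+\tfrac t2y\big).$$
Since $Hu(0)=I+D^2\varphi(x_0)$, Theorem 1.4 gives
$$C^{-1}I\le I+D^2\varphi\le CI$$
everywhere, with $C$ depending only on $n,\alpha,\Lambda$. This is the asserted bi-Lipschitz bound. ∎

## References

[AL] M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, I and II, *Comm. Pure Appl. Math.* 40 (1987) and 42 (1989).

[BT] E. Bedford, B. A. Taylor, The Dirichlet problem for a complex Monge–Ampère equation, *Invent. Math.* 37 (1976).

[Bl] Z. Błocki, Uniqueness and stability for the complex Monge–Ampère equation on compact Kähler manifolds, *Indiana Univ. Math. J.* 52 (2003).

[Bo] N. Bonnotte, From Knothe's rearrangement to Brenier's optimal transport map, *SIAM J. Math. Anal.* 45 (2013).

[C1] L. Caffarelli, A localization property of viscosity solutions to the Monge–Ampère equation and their strict convexity, *Ann. of Math.* 131 (1990).

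[C2] L. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation, *Ann. of Math.* 131 (1990).

[C3] L. Caffarelli, Some regularity properties of solutions of Monge Ampère equation, *Comm. Pure Appl. Math.* 44 (1991).

[CKNS] L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations II, *Comm. Pure Appl. Math.* 38 (1985).

[CL] L. Caffarelli, Y. Y. Li, A Liouville theorem for solutions of the Monge–Ampère equation with periodic data, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 21 (2004).

[CNS] L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations I, *Comm. Pure Appl. Math.* 37 (1984).

[CGS] G. Carlier, A. Galichon, F. Santambrogio, From Knothe's transport to Brenier's map and a continuation method for optimal transport, *SIAM J. Math. Anal.* 41 (2010).

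[CX] J. Cheng, Y. Xu, Interior $W^{2,p}$ estimate for small perturbations to the complex Monge–Ampère equation, arXiv:2301.00940.

[CE] D. Cordero-Erausquin, Sur le transport de mesures périodiques, *C. R. Acad. Sci. Paris Sér. I* 329 (1999).

[CGLWZ] G. Cui, C. Gu, N. Q. Le, L. Wang, B. Zhou, Global Hölder estimates for linearized Monge–Ampère equations in divergence form with applications to dual semigeostrophic equations and periodic homogenization, arXiv:2610.02071.

[DP] J.-P. Demailly, N. Pali, Degenerate complex Monge–Ampère equations over compact Kähler manifolds, *Internat. J. Math.* 21 (2010).

[EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, A priori $L^\infty$-estimates for degenerate complex Monge–Ampère equations, *Int. Math. Res. Not.* (2008).

[Fi] A. Figalli, *The Monge–Ampère Equation and Its Applications*, EMS, 2017.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

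[GTZ] M. Gross, V. Tosatti, Y. Zhang, Collapsing of abelian fibered Calabi–Yau manifolds, *Duke Math. J.* 162 (2013).

[HT] H.-J. Hein, V. Tosatti, Higher-order estimates for collapsing Calabi–Yau metrics, arXiv:1803.06697.

[HS] J. Hu, L. Sheng, Interior $C^2$ estimates and a Liouville theorem for the complex Monge–Ampère equation under a quadratic lower bound, arXiv:2610.28375.

[HuT] J. Hu, X. Tu, A Liouville theorem for plurisubharmonic functions with periodic complex Monge–Ampère measure, arXiv:2610.40004.

[JLTT] T. Jin, Y. Y. Li, H. V. Tran, X. Tu, Optimal convergence rates in homogenization of Monge–Ampère equations with periodic measures, arXiv:2610.03269.

[K] S. Kołodziej, Hölder continuity of solutions to the complex Monge–Ampère equation with the right-hand side in $L^p$: the case of compact Kähler manifolds, *Math. Ann.* 342 (2008).

[LLZ] C. Li, J. Li, X. Zhang, A $C^{2,\alpha}$ estimate of the complex Monge–Ampère equation, arXiv:1705.08634.

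[NWXZ] W. Niu, Y. Wang, Y. Xu, J. Zhuge, Quantitative estimates in quasiperiodic elliptic homogenization with arbitrary frequencies, arXiv:2611.39294.

[Sa] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).

[St] E. M. Stein, *Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals*, Princeton University Press, 1993.

[To1] V. Tosatti, Adiabatic limits of Ricci-flat Kähler metrics, *J. Differential Geom.* 84 (2010).

[To2] V. Tosatti, Ricci-flat metrics on Calabi–Yau manifolds, arXiv:2509.25607.

[Wa] X.-J. Wang, Some counterexamples to the regularity of Monge–Ampère equations, *Proc. Amer. Math. Soc.* 123 (1995).

[W1] Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge–Ampère equations, *Math. Res. Lett.* 19 (2012).

[W2] Y. Wang, A Liouville theorem for the complex Monge–Ampère equation, arXiv:1303.2403.

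[Y] S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I, *Comm. Pure Appl. Math.* 31 (1978).
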